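\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\bits}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Ext}{\mathsf{Ext}}
\newcommand{\twext}{\mathsf{2Ext}}
\newcommand{\CB}{\mathsf{CB}}
\newcommand{\cb}{\mathsf{cb}}
\newcommand{\Samp}{\mathsf{Samp}}
\newcommand{\Elect}{\mathsf{Elect}}

\title{A Simple Construction of Two-Source Extractors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Li \cite{Li15b}, building on Chattopadhyay and Zuckerman \cite{CZ19}, constructed a strong two-source extractor for min-entropy $k\ge\log^C n$ with $k^{\Omega(1)}$ output bits and error $n^{-\Omega(1)}$. We give a short proof of this theorem in which the only pseudorandom object taken from the literature is a seeded extractor. The construction works for $k\ge C\log^8 n$, outputs $\lfloor 0.9k\rfloor$ bits, and has error $1/n$.

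The proof has two parts. The first is a correlation breaker that is plain alternating extraction, with the advice deciding the length of each seed. The second is an election by vetoes, analyzed by inclusion--exclusion. It replaces the explicit resilient function, Braverman's theorem, and the coding step that lengthens the output.
\end{abstract}

\section{Introduction}
A randomness extractor turns imperfect randomness into nearly uniform bits. The usual assumption on the input is only that no single outcome is too likely.

\begin{definition}
A random variable $X$ has \emph{min-entropy} at least $k$ if $\Pr[X=x]\le 2^{-k}$ for every $x$. If it also takes values in $\bits^n$, it is an \emph{$(n,k)$-source}.
\end{definition}

No fixed function extracts from all such sources, so some second input is needed. Nisan and Zuckerman \cite{NZ96} took it to be a short uniform seed. Below, $\Delta(A\mid T)$ is the statistical distance between $(A,T)$ and $(U,T)$, where $U$ is a uniform string as long as $A$ and independent of $T$.

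\begin{definition}
A function $\Ext:\bits^n\times\bits^d\to\bits^m$ is a \emph{strong $(k,\eps)$-extractor} if $\Delta(\Ext(X,S)\mid S)\le\eps$ whenever $X$ is an $(n,k)$-source and $S$ is an independent uniform seed.
\end{definition}

In a \emph{two-source extractor} the second input is another weak source, independent of the first. Chor and Goldreich \cite{CG88} handled min-entropy above $n/2$, and Bourgain \cite{Bou05} went slightly below $n/2$. After much work on three or more sources (see \cite{Li13a,Li13b,Li15a,Coh15}), Chattopadhyay and Zuckerman \cite{CZ19} extracted one bit from two sources of polylogarithmic min-entropy. Li \cite{Li15b} then obtained $k^{\Omega(1)}$ bits that stay close to uniform given one of the sources.

Li's proof rests on four results:
\begin{enumerate}
\item a reduction to non-oblivious bit-fixing sources \cite{Li15a,CZ19};
\item an explicit version \cite{CZ19} of the resilient function of Ajtai and Linial \cite{AL93};
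\item Braverman's theorem that bounded independence fools $\mathsf{AC}^0$ \cite{Bra10};
\item a step that produces many bits using a good linear code and the XOR lemma.
\end{enumerate}
Later work refined these parts. In particular, Meka \cite{Mek17} and Ivanov and Viola \cite{IV24} improved and simplified the second, although its analysis still needs a sampler that is also a design, together with Janson's inequality. Majority can replace the second and third \cite{BDT17}, but it does not give polynomially small error at polylogarithmic entropy. The recent low-error extractors of \cite{Li26} need much higher entropy.

We prove Li's theorem without any of the four results, in the following stronger form.

\begin{theorem}[Main theorem]\label{thm:main}
There is a constant $C$ such that for all integers $n\ge2$ and $k$ with $C\log^8 n\le k\le n$, there is a polynomial time computable function $\twext:\bits^n\times\bits^n\to\bits^m$, with $m=\lfloor0.9k\rfloor$, such that any two independent $(n,k)$-sources $X,Y$ satisfy
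\[\Delta(\twext(X,Y)\mid Y)\le 1/n.\]
\end{theorem}

The proof cites only the seeded extractor of Guruswami, Umans and Vadhan \cite{GUV09} and the Bonferroni inequalities. The linear output length, which \cite{Li15b} asked for, takes no additional argument.

\subsection{Ballot Sources}
Our intermediate object is a square table with a label attached to each row. Its unreliable cells are confined to a small subsquare.

\begin{definition}\label{def:ballot}
Let $D=2^b$. Random variables $R_i\in\bits^m$ (\emph{labels}) and $Z_{ij}\in\bits^b$ (\emph{cells}), for $i,j\in[D]$, form a \emph{$(\delta,t,\gamma)$-ballot source} if there is a set $B\subseteq[D]$ of size at most $\delta D$ with the following property. For every $i\notin B$ and every set $S$ of at most $t$ cells outside $B\times B$, the tuple $(R_i,(Z_s)_{s\in S})$ is $\gamma$-close to uniform.
\end{definition}

Theorem~\ref{thm:elect} extracts all $m$ bits from such a source with error $O(b\delta+1/D)$, for suitable $t=O(b^2)$ and $\gamma=2^{-O(b^3)}$. Table~\ref{tab} places the resulting two-source extractor among some earlier ones.

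\begin{table}[ht]
\centering
\begin{tabular}{|c|c|c|c|}
\hline Construction & Min-entropy & Output & Error\\
\hline \cite{CG88} & $(1/2+\delta)n$ & $\Theta(n)$ & $2^{-\Omega(n)}$\\
\hline \cite{Bou05} & $(1/2-\delta_0)n$, some $\delta_0>0$ & $\Theta(n)$ & $2^{-\Omega(n)}$\\
\hline \cite{Li26} & $\delta n$ & $\Theta(n)$ & $2^{-\Omega(n)}$\\
\hline \cite{CZ19} & $\log^C n$ & $1$ & $n^{-\Omega(1)}$\\
\hline \cite{Li15b} & $\log^C n$ & $k^{\Omega(1)}$ (strong) & $n^{-\Omega(1)}$\\
\hline \cite{Li23} & $O(\log n)$ & $1$ & constant\\
\hline Theorem~\ref{thm:main} & $C\log^8 n$ & $\lfloor0.9k\rfloor$ (strong) & $1/n$\\
\hline
\end{tabular}
\caption{Some explicit two-source extractors. Here $\delta>0$ is any constant.}
\label{tab}
\end{table}

\subsection{Overview of the Constructions and Techniques}

\paragraph{The election.}
Declare a cell to be a \emph{veto} if its value is small, with the threshold chosen so that about $b$ rows are expected to contain no veto. Output the label of the first such row. A row in $B$ still has a $1-\delta$ fraction of reliable cells, so it is hardly more likely to survive than any other row. The winner is therefore very likely to lie outside $B$. Rows outside $B$ are entirely reliable and share no cells, so inclusion--exclusion shows that they behave as independent rows would.

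The survival rule is a read-once form of the Ajtai--Linial function. In the usual form the tribes share variables, and controlling their overlaps is the main difficulty; here there are no overlaps. The Bonferroni inequalities also appear in \cite{CZ19,Mek17,IV24}, and their use under bounded independence goes back at least to \cite{EGLNV92}. A multi-output Ajtai--Linial function appears in \cite{CGRS25}, and election protocols were used for extraction in \cite{Li13a}.

\paragraph{The correlation breaker.}
We need a function $\CB(X,w,\alpha)$ whose value, for most seeds $w$, is close to uniform given several values with other \emph{advice} strings $\alpha$. We use alternating extraction \cite{DP07,DW09}: $X$ and $w$ take turns as the source of a seeded extractor, and each output supplies the next seed. Each advice bit says whether that seed is long or short.

Suppose that in some round our run uses a long seed and another run uses a short one. The long seed makes our error small enough for a union bound over all values of the short seed. Our next output is then close to uniform given the other run's next seed, and this independence persists in all later rounds. Using $\alpha$ followed by its complement guarantees such a round against every other advice string.

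Correlation breakers with advice are due to Chattopadhyay, Goyal and Li \cite{CGL16}. They iterate Cohen's flip-flop \cite{Coh15}, which builds on \cite{Li13b}. That extraction preserves independence is the principle behind the mergers of \cite{CS16,CL16}, and trading seed length for tolerance of leakage is standard. Our change is to let the seed length alone carry the advice, so that there is one extractor call per round and one inductive step.

\paragraph{Filling the table.}
As in \cite{CZ19}, the source $Y$ samples seeds $w_1,\dots,w_D$, most of which are good. Cell $(i,j)$ is the XOR of two values of $\CB$, one with seed $w_i$ and one with seed $w_j$. Taking an XOR so that one good seed suffices is an idea of Ben-Aroya, Doron and Ta-Shma \cite{BDT17}. Applied to all pairs, it confines the unreliable cells to $B\times B$, where $B$ indexes the bad seeds.

\paragraph{Organization.}
Section~\ref{sec:prelim} collects the elementary facts we use. Section~\ref{sec:ext} contains the three constructions and their proofs, and Section~\ref{sec:conc} closes with some questions.

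\section{Preliminaries}\label{sec:prelim}
Logarithms are base $2$, except for $\ln$. The letter $U$ denotes a uniform string of the appropriate length, independent of everything else.

\subsection{Probability distributions}
The statistical distance of $A$ and $A'$ is $\max_\T(\Pr[A\in\T]-\Pr[A'\in\T])$, and $\Delta(A)$ is the distance of $A$ from uniform. We use the following standard facts freely.
\begin{itemize}
\item $\Delta(A\mid T)$ is the average, over $\tau\sim T$, of $\Delta(A)$ conditioned on $T=\tau$.
\item $\Delta(A\mid T)$ does not increase if $T$ is replaced by a function of $T$, if $A$ is replaced by a prefix, or if $A$ is XORed with a function of $T$.
\item If $\phi$ takes values in $[0,1]$, then $\E\,\phi(A,T)\le\E\,\phi(U,T)+\Delta(A\mid T)$.
\item $\Delta((A_1,\dots,A_u))\le\sum_i\Delta(A_i\mid A_1,\dots,A_{i-1})$.
\end{itemize}

\subsection{Inclusion--exclusion}

\begin{lemma}\label{lem:ie}
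Let $F,H_1,\dots,H_N$ be events, let $\rho,p\in[0,1]$, and let $r\ge6Np$ be a positive integer. Suppose that $\Pr[F\cap\bigcap_{v\in S}H_v]$ is within $\eta$ of $\rho p^{|S|}$ for all $S\subseteq[N]$ with $|S|\le r$. Then
\[\Big|\Pr[F\text{ occurs and no }H_v\text{ occurs}]-\rho(1-p)^N\Big|\le2^{-r}+(N+1)^r\eta.\]
\end{lemma}

\begin{proof}
By the Bonferroni inequalities, the probability lies between the two sums
\[\sum_{|S|\le u}(-1)^{|S|}\Pr\Big[F\cap\bigcap_{v\in S}H_v\Big],\qquad u=r-1,\ r.\]
Applied to independent events, the same inequalities put $\rho(1-p)^N$ between the two sums $\sum_{|S|\le u}(-1)^{|S|}\rho p^{|S|}$. These last two differ by at most $\binom Nr p^r\le(eNp/r)^r\le2^{-r}$. Each sum has at most $(N+1)^r$ terms, so it is within $(N+1)^r\eta$ of its counterpart.
\end{proof}

\subsection{Prerequisites from previous work}

\begin{theorem}[\cite{GUV09}]\label{thm:guv}
There is a constant $c_0\ge1$ such that whenever $0<\eps\le1/2$ and $c_0\log(n/\eps)\le\kappa\le n$, there is a polynomial time computable strong $(\kappa,\eps)$-extractor on $n$ bits with seed length $\lceil c_0\log(n/\eps)\rceil$ and output length $\lfloor0.99\kappa\rfloor$.
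\end{theorem}

It is well known that extractors tolerate a short leak from the source.

\begin{lemma}\label{lem:leak}
Let $\Ext$ be a strong $(\kappa,\eps)$-extractor, let $V$ have min-entropy at least $\kappa+\lambda+\log(1/\eps)$, and let $L$ be a string of $\lambda$ or fewer bits (of fixed length), arbitrarily correlated with $V$. Then $\Delta(\Ext(V,U)\mid U,L)\le2\eps$.
\end{lemma}

\begin{proof}
The values of $L$ of probability below $\eps2^{-\lambda}$ have total probability at most $\eps$. Conditioned on any other value, $V$ has min-entropy at least $\kappa$.
\end{proof}

\section{The Constructions of Extractors}\label{sec:ext}

\subsection{The extractor for ballot sources}

\begin{construction}[$\Elect$]
The input consists of labels $R_i\in\bits^m$ and cells $Z_{ij}\in\bits^b$ for $i,j\in[D]$, where $D=2^b$. Let $h=\lfloor\ln(D/b)\rfloor$.
\begin{enumerate}
\item Read each cell as an integer in $\{0,\dots,D-1\}$, and call it a \emph{veto} if it is less than $h$.
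\item Say that row $i$ \emph{survives} if none of $Z_{i1},\dots,Z_{iD}$ is a veto.
\item Output the label of the first surviving row, or $0^m$ if there is none.
\end{enumerate}
\end{construction}

\begin{theorem}\label{thm:elect}
Let $b$ be larger than an absolute constant, and put $t=120b^2$ and $\gamma=D^{-3t}$. On every $(\delta,t,\gamma)$-ballot source, the output of $\Elect$ is $(10b\delta+2/D)$-close to uniform.
\end{theorem}

\begin{proof}
We may assume $b\delta\le0.1$. Let $B$ be as in Definition~\ref{def:ballot} and let $G=[D]\setminus B$, so that $|G|\ge(1-\delta)D\ge0.9D$. A uniform cell is a veto with probability $p=h/D$, and a uniform row survives with probability $q=(1-p)^D$. We have $h\le b$ and $b/D\le e^{-h}\le eb/D$. Since $e^{-h-h^2/D}\le q\le e^{-h}$, for large $b$ we get
\[0.9\,b/D\le q\le3b/D.\]

Put $r=18b$, and fix a set $\T\subseteq\bits^m$ of density $\rho$. Let $i\in G$, and let $K$ be a set of at most $(r+1)D$ cells outside $B\times B$. Apply Lemma~\ref{lem:ie}, with $t$ in place of $r$, to the event $F=\{R_i\in\T\}$ and the veto events of the cells in $K$. Its hypotheses hold with $\eta=\gamma$, by Definition~\ref{def:ballot} and because $6|K|p\le6(r+1)b\le t$. As $|K|+1\le D^2$, we obtain
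\begin{equation}\label{eq:cells}
\Big|\Pr[R_i\in\T\text{ and }K\text{ contains no veto}]-\rho(1-p)^{|K|}\Big|\le2^{-t}+D^{2t}\gamma\le2^{1-t}.
\end{equation}

\emph{Rows in $B$.} If a row $i'\in B$ survives, then $K=\{i'\}\times G$ contains no veto. By \eqref{eq:cells} with $\T=\bits^m$, this has probability at most
\[e^{-h(1-\delta)}+2^{1-t}\le e^{1.1}b/D+2^{1-t}\le4b/D.\]
So the probability that some row in $B$ survives is at most $4b\delta$.

\emph{Rows in $G$.} Let $i$ be the $u$-th smallest element of $G$. Let $F$ be the event that row $i$ survives and $R_i\in\T$, and let $H_1,\dots,H_{u-1}$ be the survival events of the earlier rows of $G$. For $|S|\le r$, the event $F\cap\bigcap_{v\in S}H_v$ says that $R_i\in\T$ and that $|S|+1$ whole rows of $G$ contain no veto. By \eqref{eq:cells}, its probability is within $2^{1-t}$ of $(\rho q)q^{|S|}$. Since $r\ge6Dq$, Lemma~\ref{lem:ie} applies again, with error at most $2^{-r}+D^r2^{1-t}\le D^{-2}$. Thus
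\[\Pr[i\text{ is the first surviving row of }G\text{, and }R_i\in\T]\ge\rho q(1-q)^{u-1}-D^{-2}.\]

These events are disjoint for different $i$. If one of them occurs and no row in $B$ survives, the output lies in $\T$. Summing over $u$ and using $(1-q)^{|G|}\le e^{-0.81b}\le1/D$ gives
\[\Pr[\text{the output lies in }\T]\ge\rho\big(1-(1-q)^{|G|}\big)-1/D-4b\delta\ge\rho-2/D-4b\delta.\]
This holds for every $\T$, which proves the theorem.
\end{proof}

\subsection{The correlation breaker}
Let $n,k,a,t$ be positive integers and let $0<\eta\le1/2$. Assume that
\begin{equation}\label{eq:k}
c_1\,at^2\big(at+\log(n/\eta)\big)\le k\le n
\end{equation}
for a large constant $c_1$. Put $\ell=\lfloor0.99k\rfloor$, $m=\lfloor0.9k\rfloor$ and $\kappa=0.95k$. From Theorem~\ref{thm:guv} take two strong extractors $\Ext_0,\Ext_1$ on $n$ bits for min-entropy $\kappa$, with outputs cut to $m$ bits. Their seed lengths are $d_0,d_1$, and their errors are
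\[\eps_0=\frac{\eta^2}{(4a+2)\,2^{a(t+1)}},\qquad\eps_1=2^{-td_0}\eps_0.\]
Then $a\le d_0\le d_1$, with $d_0=O(at+\log(n/\eta))$ and $d_1=O(td_0)$. Let $\lambda=(2a+2)(t+1)d_1$. For large $c_1$, condition \eqref{eq:k} gives $d_1\le m$ (in particular both extractors exist) and
\begin{equation}\label{eq:budget}
\kappa+\lambda+\log(1/\eps_1)\le\ell.
\end{equation}

\begin{construction}[$\CB$]
The input is $x\in\bits^n$, a seed $w\in\bits^\ell$, and advice $\alpha\in\bits^a$.
\begin{enumerate}
\item Let $\beta_0\beta_1\cdots\beta_{2a+1}$ be the string $0\,\alpha\,\overline\alpha\,0$, where $\overline\alpha$ is the bitwise complement of $\alpha$.
\item Let $v_r=x$ for odd $r$, and let $v_r=w$, padded with zeros to $n$ bits, for even $r$.
\item Start with $o_0=w$. Writing $s_r$ for the first $d_{\beta_r}$ bits of $o_r$, compute
\[o_{r+1}=\Ext_{\beta_r}(v_{r+1},s_r)\qquad(r=0,\dots,2a).\]
\item Output $\CB(x,w,\alpha)=o_{2a+1}\in\bits^m$.
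\end{enumerate}
\end{construction}

Write $\cb(x,w,\alpha)$ for the first $a$ bits of the output; it is a prefix of $s_{2a+1}$. Call a seed $w$ \emph{good for $X$} if
\begin{equation}\label{eq:good}
\Delta\big(\CB(X,w,\alpha)\ \big|\ \cb(X,w^1,\alpha^1),\dots,\cb(X,w^t,\alpha^t)\big)\le\eta
\end{equation}
for every $\alpha$, all seeds $w^1,\dots,w^t$, and all $\alpha^1,\dots,\alpha^t$ different from $\alpha$. The same bound then holds when we condition on fewer than $t$ values.

\begin{theorem}\label{thm:cb}
For every $(n,k)$-source $X$, all but an $\eta$ fraction of the seeds are good for $X$.
\end{theorem}

\begin{proof}
Fix $\alpha$ and $\alpha^1,\dots,\alpha^t\ne\alpha$. For each $w$, let $g_1(w),\dots,g_t(w)$ be seeds $w^1,\dots,w^t$ that maximize the left side of \eqref{eq:good}, and let $f(w)$ be the maximum. Let $W$ be a uniform seed independent of $X$. We will show that
\begin{equation}\label{eq:goal}
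\E f(W)\le(4a+2)\eps_0.
\end{equation}
Markov's inequality then gives $\Pr[f(W)>\eta]\le\eta2^{-a(t+1)}$, and a union bound over the advice strings finishes the proof. (This worst-case choice of the other seeds follows \cite{CZ19}.)

\emph{The transcript.} Consider the \emph{main run} of $\CB$ on $(X,W,\alpha)$, with variables $\beta_r,V_r,O_r,S_r$. For $j\in[t]$, consider also the run on $(X,g_j(W),\alpha^j)$, whose variables carry the superscript $j$. Let
\[J_r=\{j\in[t]:\ \beta_u=1\text{ and }\beta_u^j=0\text{ for some }u<r\}.\]
Then $J_0=\emptyset$. Also $J_{2a+1}=[t]$, because $\alpha\overline\alpha$ has a $1$ in some position where $\alpha^j\overline{\alpha^j}$ has a $0$. Let $T_r$ consist of
\begin{center}
the seeds of all $t+1$ runs in the rounds $u<r$, together with $S_r^j$ for $j\in J_r$.
\end{center}
Each $T_r$ with $r\le2a+1$ has at most $\lambda$ bits. In any run, the seed of round $u$ is determined by $V_u$ and the previous seed of that run (by $V_0$ alone if $u=0$). So an event $T_r=\tau$ is the intersection of an event about $X$ with an event about $W$. Hence $X$ and $W$ are independent given $T_r$.

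We claim that for $0\le r\le2a$,
\begin{equation}\label{eq:step}
\Delta(O_{r+1}\mid T_{r+1},V_r)\le\Delta(O_r\mid T_r)+2\eps_0.
\end{equation}
Since $O_0=W$ is uniform and $T_0$ is empty, induction then gives $\Delta(O_{2a+1}\mid T_{2a+1},W)\le(4a+2)\eps_0$. This implies \eqref{eq:goal}, because $T_{2a+1}$ contains $\cb(X,g_j(W),\alpha^j)$ for every $j\in[t]$.

\emph{Proof of \eqref{eq:step}.} Let $P$ be the list of seeds $S_r^j$ for $j\in J_{r+1}\setminus J_r$. If $\beta_r=0$, the list is empty. If $\beta_r=1$, it consists of at most $t$ seeds of length $d_0$. In either case $P$ ranges over a set of at most $\eps_0/\eps_{\beta_r}$ strings.

For each string $\pi$ in this set, let $M_\pi$ be the value that $(S_{r+1}^j)_{j\in J_{r+1}}$ takes when it is computed with $\pi$ in place of $P$. The other seeds needed for this computation, namely $S^j_r$ for $j\in J_r$, are part of $T_r$. So $M_\pi$ is a function of $T_r$ and $V_{r+1}$. Define
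\[\phi_\pi(s,\tau)=\Delta\big(\Ext_{\beta_r}(V_{r+1},s)\mid M_\pi\big),\quad\text{computed conditionally on }T_r=\tau.\]
The pair $(T_r,M_\pi)$ has at most $\lambda$ bits, and $V_{r+1}$ has min-entropy at least $\ell$. By \eqref{eq:budget} and Lemma~\ref{lem:leak},
\[\E\,\phi_\pi(U,T_r)=\Delta\big(\Ext_{\beta_r}(V_{r+1},U)\mid U,T_r,M_\pi\big)\le2\eps_{\beta_r}\qquad\text{for every }\pi.\]

Now condition on $T_r$ and $V_r$. This fixes the round-$r$ seeds of all runs, including $S_r$ and $P$, and the only remaining part of $T_{r+1}$ is $M_P$. By conditional independence, $V_{r+1}$ is distributed as it is given $T_r$ alone. Therefore
\begin{align*}
\Delta(O_{r+1}\mid T_{r+1},V_r)&=\E\,\phi_P(S_r,T_r)\ \le\ \E\max_\pi\phi_\pi(S_r,T_r)\\
&\le\Delta(S_r\mid T_r)+\E\max_\pi\phi_\pi(U,T_r)\\
&\le\Delta(O_r\mid T_r)+\sum_\pi2\eps_{\beta_r}\ \le\ \Delta(O_r\mid T_r)+2\eps_0.\qedhere
\end{align*}
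\end{proof}

\subsection{The two-source extractor}
Let $C\log^8n\le k\le n$ with $C$ a large constant; this also forces $n$ to be large. Let $\Samp:\bits^n\times\bits^b\to\bits^\ell$ be the $(k,n^{-2})$-extractor of Theorem~\ref{thm:guv}, where $\ell=\lfloor0.99k\rfloor$ and $b=\lceil3c_0\log n\rceil$. Identify its seeds with $[D]$, where $D=2^b$, and note that $n^3\le D\le2n^{3c_0}$.

Take $t=120b^2$ and $\gamma=D^{-3t}$ as in Theorem~\ref{thm:elect}. Use $\CB$ with $a=2b+2$, with $\eta=\gamma/(t+1)$, and with $2t$ in place of $t$. The left side of \eqref{eq:k} is then $O(b\cdot b^4\cdot b^3)=O(\log^8n)$, so \eqref{eq:k} holds. Triples in $[D]\times[D]\times\{0,1,2\}$ serve as $a$-bit advice strings.

\begin{construction}[$\twext$]
The input is $x,y\in\bits^n$.
\begin{enumerate}
\item For $i\in[D]$, let $w_i=\Samp(y,i)$ and $R_i=\CB(x,w_i,(i,i,2))$.
\item For $i,j\in[D]$, let $Z_{ij}$ be the first $b$ bits of
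\[\cb(x,w_i,(i,j,0))\oplus\cb(x,w_j,(i,j,1)).\]
\item Output the result of $\Elect$ on these labels and cells.
\end{enumerate}
\end{construction}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The construction runs in polynomial time because $D=n^{O(1)}$. For each $y$, let $B_y$ be the set of $i$ for which $\Samp(y,i)$ is not good for $X$, and let $\delta_y=|B_y|/D$. The set of good seeds does not depend on $y$, and $\Samp(Y,U)$ is $n^{-2}$-close to uniform. So Theorem~\ref{thm:cb} gives
\[\E\,\delta_Y\le\eta+n^{-2}\le2n^{-2}.\]

Fix $y$. We check that the labels and cells computed from $(X,y)$ form a $(\delta_y,t,\gamma)$-ballot source. Take $i\notin B_y$ and at most $t$ cells outside $B_y\times B_y$. These cells use at most $2t$ calls to $\cb$, and no two calls in the construction have the same advice. In each of the cells, at least one of the two calls has a good seed. By \eqref{eq:good}, that call is $\eta$-close to uniform given all the other calls used by these cells. Hence each cell is $\eta$-close to uniform given the other cells. Since $w_i$ is good, $R_i$ is likewise $\eta$-close to uniform given all of these cells. The whole tuple is therefore within $(t+1)\eta=\gamma$ of uniform, as required.

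Finally, $X$ and $Y$ are independent, so Theorem~\ref{thm:elect} yields
\[\Delta(\twext(X,Y)\mid Y)=\E_{y\sim Y}\,\Delta(\twext(X,y))\le10b\,\E\,\delta_Y+\frac2D\le\frac{20b}{n^2}+\frac2{n^3}\le\frac1n.\qedhere\]
\end{proof}

\section{Conclusions and Open Problems}\label{sec:conc}
The proof is short because the reduction keeps more structure than a non-oblivious bit-fixing source records: we know the shape of the set of unreliable cells. For the same reason, it does not reprove the extractors for general non-oblivious bit-fixing sources of \cite{CZ19,Li15b}, which have other uses.

We have not optimized the entropy. It would be interesting to know how close an argument this short can come to the $O(\log n)$ that \cite{Li23} achieves with constant error.

Negligible error seems to need a different idea. Even when $B$ is a single row, that row wins the election with probability about $1/D$, and $D$ must be polynomial in $n$.

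\end{document}
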